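\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\ord}{\operatorname{ord}}

\title{Lamplighters over surface groups have decidable rational subsets\\ exactly when the lamps are finite abelian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be the fundamental group of a closed hyperbolic surface and let $H$ be a finitely generated group. We prove that the wreath product $H\wr G$ has decidable rational subset membership problem if and only if $H$ is finite and abelian. Lohrey, Steinberg and Zetzsche conjectured that this problem is undecidable whenever $H$ is nontrivial and $G$ is not virtually free. Their conjecture thus fails for base groups that are finitely presented, hyperbolic and linear. The algorithm is a reduction to monadic second-order logic on graphs of bounded treewidth, and it rests on two geometric results. First, a strongly connected automaton walking on $G$ either has loops forming a subgroup of finite index, or has only runs whose convex hulls have bounded inradius. Second, finitely generated modules of lamp configurations are effectively quasiconvex.
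\end{abstract}

\section{Introduction}

A subset of a group is \emph{rational} if it is accepted by a finite automaton whose transitions are labeled by group elements. The \emph{rational subset membership problem} asks whether a given element lies in a given rational subset. It contains the subgroup and submonoid membership problems. It is decidable in free groups by a theorem of Benois \cite{Benois}, but groups in which it is decidable are rather scarce (see the survey \cite{Lohrey}).

In a wreath product $H\wr G$ the problem has a concrete meaning. An automaton walks on the Cayley graph of $G$, where each vertex carries a lamp with values in $H$. The automaton can modify nearby lamps but cannot read them, and we ask whether it can reach a prescribed position with prescribed lamp values. Lohrey and Steinberg \cite{LS} encoded tilings to show that this is undecidable for $G=\Z^2$ and any $H\neq1$. Lohrey, Steinberg and Zetzsche \cite{LSZ} proved that it is decidable when $H$ is finite and $G$ is virtually free, and undecidable in $\Z\wr\Z$. They conjectured that it is undecidable for \emph{every} nontrivial $H$ and \emph{every} $G$ that is not virtually free. Their reason is that the Cayley graph of such a group has unbounded treewidth \cite{KL}, so it has arbitrarily large grid minors on which tilings might be encoded.

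Surface groups are a natural test for this conjecture. On them the grid heuristic gives the right answer to related questions: monadic second-order (MSO) logic is undecidable \cite{KL}, and so is the domino problem \cite{ABM}. The heuristic is known to fail for the snake tiling problem, on a group that Bartholdi and Salo constructed for this purpose \cite{BS}.

\subparagraph*{Contributions.}
We solve the problem over surface groups for all lamp groups. Call $G$ a \emph{virtual surface group} if it has a subgroup of finite index isomorphic to the fundamental group of a closed orientable surface of genus at least $2$. Theorems~\ref{thm:decidable} and~\ref{thm:undecidable} show that, for such a group $G$ and any finitely generated group $H$, the following are equivalent:
\begin{itemize}
\item rational subset membership is decidable in $H\wr G$;
\item $H$ is finite and abelian.
\end{itemize}
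In particular $(\Z/2)\wr\langle a,b,c,d\mid[a,b][c,d]\rangle$ is a counterexample to the conjecture. Surface groups thus sit strictly between free groups, where all finite lamp groups give a decidable problem, and $\Z^2$, where only the trivial one does.

Our algorithm uses MSO logic, even though this logic is undecidable on $G$. We show that the search for a solution can be confined to convex subsets of the Cayley graph whose treewidth has a computable bound. This takes two results, one on runs of automata (Theorem~\ref{thm:runs}) and one on modules (Theorem~\ref{thm:modules}).

\subparagraph*{Warm-up examples.}
There are two quite different ways for an automaton to cover a large region.

\begin{example}[Reversible walks]\label{ex:linear}
Let $H$ be finite abelian. Take one state, with loops labeled by the generators of $G$, by their inverses, and by lamp configurations $\nu_1,\dots,\nu_m$. The automaton can go anywhere and come back. The configurations it produces form the module generated by the $\nu_i$, so membership is a question of linear algebra over a group ring.
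\end{example}

\begin{example}[Sweeping a square]\label{ex:sweep}
In $\Z^2$, consider the automaton that moves right for a while, then left for a while, then up once, and starts again. It covers arbitrarily large squares, yet is never twice at the same place in the same state. A choice made at a cell cannot be repeated or undone, and this is what allows it to choose one tile per cell.
\end{example}

Theorem~\ref{thm:runs} says that nothing like Example~\ref{ex:sweep} exists on a surface group. An automaton that covers large regions does so with a component that behaves as in Example~\ref{ex:linear}.

\subparagraph*{Comparison with earlier work on surface groups.}
The case $H=1$ is part of our statement. There, subgroup membership is classical \cite{Scott,Schupp}, and special families of submonoids are treated by Foniqi and Gray \cite{FG} and by Asencio-Mart\'in et al.\ \cite{ABDFR}. Jacques and Short \cite{JS} studied forward and backward limit sets of semigroups of isometries of the hyperbolic plane, and showed how overlaps between these sets force a semigroup to be a group. The last step in our proof of Theorem~\ref{thm:runs} uses limit sets in the same way. On the linear side, Avramidi \cite{Avramidi} gave a division algorithm for group rings of surfaces of large genus, and Dong \cite{Dong} recently decided subgroup membership in $H\wr\Z^n$ for finite $H$ using standard bases. We need only the one-variable form of the leading term argument behind such bases (Lemma~\ref{lem:strip}).

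\section{Formal definitions}

\subparagraph*{Wreath products.}
We write $H^{(G)}$ for the group of finitely supported maps $G\to H$, on which $G$ acts by $(gf)(x)=f(g^{-1}x)$. Then $H\wr G=H^{(G)}\rtimes G$, and $\pi:H\wr G\to G$ denotes the projection. We use two known facts.
\begin{itemize}
\item[(R1)] Decidability of rational subset membership passes to finitely generated subgroups and to overgroups of finite index \cite{Grunschlag,KSS}.
\item[(R2)] If $K\leq G$ has index $m$, then $H^m\wr K$ is isomorphic to a subgroup of index $m$ of $H\wr G$ \cite{LSZ}.
\end{itemize}

\subparagraph*{The pentagon group.}
Let $W$ be the group generated by the set $S=\{s_0,\dots,s_4\}$ of reflections in the sides of a regular right-angled pentagon of the hyperbolic plane $\Hyp$. It is a virtual surface group. Any two closed orientable hyperbolic surfaces have homeomorphic finite covers. Hence every virtual surface group has a subgroup of finite index isomorphic to an orientation-preserving subgroup of finite index of $W$.

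Let $o$ be the center of the pentagon. We identify $g\in W$ with the point $go$, and draw the edges of the Cayley graph as hyperbolic segments, of common length $\kappa$. This gives a plane graph. Its metric is $d$, its balls are $B(g,k)$, and $T^{+D}$ is the $D$-neighborhood of a set $T$ for $d$. The hyperbolic metric is $\dist$, and $\mathbb D(z,t)$ is an open hyperbolic disc. Segments, rays and horoballs are always hyperbolic.

A \emph{wall} is the axis of a reflection of $W$. The elements of $W$ on one side of a wall form a \emph{half-space}. A subset of $W$ is \emph{convex} if it contains all shortest paths of the graph between its points. The following facts are standard \cite{Davis,BC,Beardon}.
\begin{itemize}
\item[(W1)] The number of walls separating $x$ from $y$ is $d(x,y)$. Two distinct walls are disjoint or cross at a right angle. So no three walls cross pairwise, and at most one wall crosses two given disjoint walls.
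\item[(W2)] Convex sets are intersections of half-spaces, and finite sets have finite convex hulls. A shortest path from $x$ to a convex set $Y\neq\emptyset$ crosses exactly the walls that separate $x$ from $Y$.
\item[(W3)] Every word over $S$ can be turned into any reduced (that is, shortest) word for the same element by deleting factors $ss$ and swapping adjacent commuting letters. Reduced words form a regular language.
\item[(W4)] The stabilizer in $W$ of a point of $\partial\Hyp$ lies within bounded distance of a line. The pairs of fixed points of hyperbolic elements of $W$ are dense in $\partial\Hyp\times\partial\Hyp$.
\end{itemize}

\subparagraph*{Automata and runs.}
Until Section~\ref{sec:undec}, $A$ is a finite abelian group of exponent $e$, and automata are over $A\wr W$. After subdividing transitions, all labels have the form $(f,s)$ with $f\in A^{(W)}$ and $s\in S\cup\{1\}$. A \emph{configuration} is a pair $(g,q)$ of a \emph{position} $g\in W$ and a state $q$. A transition from $p$ to $q$ labeled $(f,s)$ leads from $(g,p)$ to $(gs,q)$ and adds $gf$ to the lamps. A \emph{run} is a finite sequence of such steps, starting from any configuration. Its \emph{trace} is its set of positions. We also view a run as a curve in $\Hyp$. The group $W$ acts on runs by left translation.

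\begin{definition}
For a state $q$, let $M_q\subseteq W$ be the monoid of projections of labels of closed paths at $q$. A strongly connected component of the automaton is \emph{wide} if it has a state $q$ such that $M_q$ is a subgroup of finite index of $W$.
\end{definition}

\begin{lemma}\label{lem:monoid}
If $M\subseteq W$ is a submonoid and $W=M\Phi$ for a finite set $\Phi$, then $M$ is a subgroup of finite index.
\end{lemma}
\begin{proof}
Write $g\preceq h$ when $g^{-1}h\in M$. This is a left-invariant preorder, and every element is below some element of the finite set $\Phi^{-1}$. So a maximal element exists. By invariance $1$ is maximal, which means that $M$ is a group.
\end{proof}

\subparagraph*{Narrow sets and MSO logic.}
For $k\geq1$, a set $T\subseteq W$ is \emph{$k$-narrow} if $\hull(T)$ contains no ball $B(g,k)$. By (W2), this means that every such ball meets a half-space disjoint from $T$.

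\begin{lemma}\label{lem:thicken}
If $T$ is $k$-narrow, then $T^{+D}$ is $(k+D)$-narrow.
\end{lemma}
\begin{proof}
Let $U$ be a half-space and $x\in U$. By (W2), a wall crossed by some edge $\{x,xs_i\}$ separates $x$ from $W\setminus U$. The wall crossed by $\{x,xs_{i+2}\}$ (indices modulo $5$) is disjoint from it. So $xs_{i+2}$ lies in a half-space strictly contained in $U$. Now start from a half-space that misses $T$ and meets $B(g,k)$, and repeat this step $D$ times. We get a half-space that meets $B(g,k+D)$ and is separated from $T$ by $D+1$ walls.
\end{proof}

We view a subset of $W$ as an induced subgraph of the Cayley graph, with edges labeled by $S$. We assume familiarity with MSO logic \cite{CE}. We recall that it is decidable, given an MSO sentence and an integer $m$, whether the sentence holds in some finite edge-labeled graph of treewidth at most $m$ \cite{Courcelle,CE}.

\begin{lemma}\label{lem:mso}
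Given $k$ and an MSO sentence, one can decide whether the sentence holds in some nonempty finite convex $k$-narrow subset of $W$.
\end{lemma}
\begin{proof}
A nonempty graph $Y$ with edges labeled by $S$ is isomorphic to a convex subset of $W$ if and only if:
\begin{enumerate}
\item it is connected, and each vertex has at most one edge of each label;
\item when $s$ and $t$ commute, the ends of any walk labeled $st$ are joined by a walk labeled $ts$;
\item no closed walk is labeled by a nonempty reduced word.
\end{enumerate}
These conditions are clearly necessary. Conversely, by 1, 2 and (W3), the ends of a walk labeled $w$ are joined by a walk labeled by any reduced word for $w$. With 3, a walk is therefore closed if and only if its label is trivial in $W$. So the choice of a base vertex embeds $Y$ onto a convex set.

The three conditions are expressible in MSO, the last one because reduced words form a regular language. The inclusion $B(y,k)\subseteq Y$ says that all vertices at distance less than $k$ from $y$ have degree $5$, so narrowness is expressible too.

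It remains to bound the treewidth of a finite convex $k$-narrow set $Y$. Every vertex of $Y$ is within distance $k-1$ of a vertex that has a neighbor outside $Y$. This neighbor lies in a half-space disjoint from $Y$, which is infinite and connected, so it lies in the outer face of $Y$. Adding one vertex in the outer face thus gives a planar graph of radius at most $k$. Such a graph has treewidth at most $3k+1$ \cite{RS3}.
\end{proof}

\section{Narrowness results}

\subsection{Runs of automata}

Lamps play no role in this subsection.

\begin{theorem}\label{thm:runs}
If an automaton has no wide component, then there is $k$ such that all its runs have $k$-narrow traces.
\end{theorem}

The main task is to show that a run cannot go around a large disc. Here is the idea. If runs did go around larger and larger discs, then in the limit we would find rays that no run through a given configuration can cross. A finite family of such rays is enough to attach one to every point where a run borders a large empty disc. All these rays must leave the enclosed region through the same small opening. This leaves room for only linearly many border points, whereas hyperbolic geometry produces exponentially many.

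Until the proof of the theorem, we fix a component $C$ that is not wide and consider only runs with states in $C$. We write $u\to v$ if there is a run from $u$ to $v$. Let $F(v)\subseteq\Hyp$ be the union of the runs starting at $v$, and $P(v)$ the union of the runs ending at $v$. If $u\to v$, then $F(v)\subseteq F(u)$ and $P(u)\subseteq P(v)$.

\begin{lemma}\label{lem:horo}
For $q\in C$, each of $F(1,q)$ and $P(1,q)$ misses two horoballs with distinct centers.
\end{lemma}
\begin{proof}
Reversing the automaton exchanges $F$ and $P$, so we treat only $F=F(1,q)$. Put $M=M_q$. As $C$ is strongly connected, $F$ lies within bounded distance of $M$.

Suppose that $F$ meets every horoball. Then so does $M$. For $m\in M$, the function $z\mapsto\dist(m,z)-\dist(o,z)$ extends continuously to $\Hyp\cup\partial\Hyp$, and at each boundary point one of these functions is less than $-1$. By compactness there is $R$ such that, whenever $\dist(o,z)\geq R$, some $m\in M$ satisfies $\dist(o,m^{-1}z)<\dist(o,z)-1$. Iterating, for every $g\in W$ there is $m\in M$ with $\dist(o,m^{-1}g)<R$. By Lemma~\ref{lem:monoid}, $C$ is wide, a contradiction.

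So $F$ misses a horoball $\mathcal B$, with center $\xi$. For $m\in M$ we have $mF=F(m,q)\subseteq F$, so $F$ also misses $m^{-1}\mathcal B$. If some $m\in M$ moves $\xi$, we are done. Otherwise $F$ lies within bounded distance of a line by (W4), and the conclusion is clear.
\end{proof}

\subparagraph*{Enclosed points.}
The \emph{chord} of a run $\alpha$ is the segment joining its two ends. Let $\widehat\alpha$ be the closed curve formed by $\alpha$ and its chord. A point outside $\widehat\alpha$ is \emph{enclosed} by $\alpha$ if $\widehat\alpha$ has nonzero winding number around it. Its \emph{depth} is then its distance to $\widehat\alpha$. We will often use that a segment at large distance from a point is seen from this point under a small angle.

\begin{lemma}\label{lem:enclosed}
There is $L$ with the following property. If $\alpha$ is a run from $u$ to $v$, and $w\to u$ or $v\to w$, then the position of $w$ is not enclosed by $\alpha$ at depth $L$ or more.
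\end{lemma}
\begin{proof}
We may assume $w=(1,q)$. Then $\alpha$ lies in $F(w)$ or in $P(w)$. By Lemma~\ref{lem:horo} it misses two rays with distinct endpoints, which can be taken from a fixed finite list. If $L$ is large, these rays start in $\mathbb D(o,L)$, and no segment at distance at least $L$ from $o$ meets both. So if $\widehat\alpha$ misses $\mathbb D(o,L)$, one of the rays joins this disc to infinity without meeting $\widehat\alpha$. The winding number around $o$ is then zero.
\end{proof}

\subparagraph*{Shores and barriers.}
For $t>\kappa$, a \emph{$t$-shore} with state $q$ consists of a run $\alpha$, an occurrence of a configuration $(x,q)$ in $\alpha$, and a point $z$ with $\dist(x,z)=t$, such that:
\begin{itemize}
\item $\alpha$ misses $\mathbb D(z,t-\kappa)$;
\item both segments from $x$ to the ends of $\alpha$ pass within distance $1$ of $z$.
\end{itemize}
Its \emph{direction} is the endpoint of the ray from $o$ through $x^{-1}z$. We measure angles on $\partial\Hyp$ from $o$. Let $\Xi_q\subseteq\partial\Hyp$ be the set of limits of directions of $t_n$-shores with state $q$, where $t_n\to\infty$.

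For $\xi\in\partial\Hyp$, take upper half-plane coordinates in which $o=i$ and $\xi=\infty$. Let $\Sigma(\xi)$ be the set of points with $\operatorname{Im}z\geq\exp(L+2\kappa+1)$ that lie within distance $L+\kappa+1$ of the imaginary axis. This \emph{sector} is bounded by a horizontal \emph{bottom} and two Euclidean half-lines, its \emph{sides}. It is contained in the open horoball $\mathcal B_\xi=\{\operatorname{Im}z>\exp\kappa\}$. When $z\to\xi$, each compact subset of $\mathcal B_\xi$ is eventually contained in $\mathbb D(z,\dist(o,z)-\kappa)$.

\begin{lemma}\label{lem:barrier}
If $\xi\in\Xi_q$, then each of $F(1,q)$ and $P(1,q)$ misses at least one side of $\Sigma(\xi)$.
\end{lemma}
\begin{proof}
Suppose that $F(1,q)$ meets both sides. Then two configurations reachable from $(1,q)$ have positions $z_1,z_2$ on opposite sides of the imaginary axis, each at distance at least $L+1$ from this axis and from the complement of $\mathcal B_\xi$.

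Take $t_n$-shores at $(1,q)$ with $t_n\to\infty$ and directions tending to $\xi$. Let $\beta_n$ be the part of the $n$-th run that precedes the marked occurrence of $(1,q)$. The runs $\beta_n$ eventually miss any compact subset of $\mathcal B_\xi$, and their chords converge to the ray $[o,\xi)$. So for large $n$, both $z_1$ and $z_2$ are at distance at least $L$ from $\widehat{\beta_n}$, and the segment $[z_1,z_2]$ crosses $\widehat{\beta_n}$ exactly once. The winding numbers around $z_1$ and $z_2$ differ by one, so one of these points is enclosed. This contradicts Lemma~\ref{lem:enclosed}. For $P(1,q)$, use the parts that follow the marked occurrence.
\end{proof}

\begin{lemma}\label{lem:depth}
The depths of the points enclosed by runs in $C$ are bounded.
\end{lemma}
\begin{proof}
We first choose constants. The bottom of $\Sigma(\xi)$ is a compact subset of $\mathcal B_\xi$. So there are $\varepsilon>0$ and $t_0>\kappa$, independent of $\xi$ by symmetry, such that this bottom lies in $\mathbb D(z,t-\kappa)$ whenever $t=\dist(o,z)\geq t_0$ and the direction of $z$ is within $\varepsilon$ of $\xi$. Choose a finite $\varepsilon/2$-dense subset $\Xi'_q$ of each $\Xi_q$. Then choose $t\geq t_0$ such that the direction of every $t$-shore with state $q$ is within $\varepsilon$ of a point of $\Xi'_q$. Let $s$ be a large number, to be fixed at the end, such that $\varphi=\pi\exp(-s/2)\leq1/6$.

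Suppose that depths are unbounded. Take a run $\alpha$ and a point $c$ of maximal depth $r$ among those enclosed by $\alpha$. We take $r$ so large that $t(s+2)\leq r-s$, and that the chord, as well as any disc of radius $\kappa$ centered at distance at least $r$ from $c$, is seen from $c$ under an angle at most $\varphi$. In the rest of the proof, the angle between two points is measured at $c$.

\emph{Step 1: exponentially many positions.}
Fix a point of the chord. Let $z'$ be any point with $\dist(c,z')=s$ that makes an angle at least $\pi/2$ with this fixed point. Then $z'$ is enclosed, so its depth $t'$ is at most $r$. Let $y\in\widehat\alpha$ be nearest to $z'$, put $r'=\dist(c,y)\in[r,r+s]$, and let $\theta$ be the angle between $y$ and $z'$. The law of cosines gives
\[
\cosh s\cosh r'-\sinh s\sinh r'\cos\theta=\cosh t'\leq\cosh r'.
\]
Hence $\cos\theta\geq\tanh(s/2)$, and so $\theta\leq\varphi$. In particular $y$ is not on the chord.

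Choose a configuration $(x,q)$ of $\alpha$ with $\dist(x,y)\leq\kappa$. The angle between $x$ and $z'$ is at most $2\varphi$. As $z'$ ranges over a half-circle, we therefore obtain at least $\pi/(4\varphi)=\exp(s/2)/4$ distinct positions $x$. Each satisfies $r\leq\dist(c,x)\leq r+s+\kappa$. Each makes an angle at least $\pi/2-3\varphi>1$ with every point of the chord. It follows that
\begin{equation}\label{eq:near}
\text{every segment from $x$ to a point of the chord passes within distance $2$ of $c$.}
\end{equation}

\emph{Step 2: each position carries a barrier that meets the chord.}
We have $\dist(x,z')\geq r-s\geq t$. Let $z\in[x,z']$ be at distance $t$ from $x$. Then $\mathbb D(z,t-\kappa)\subseteq\mathbb D(z',t')$, and this last disc consists of enclosed points. By \eqref{eq:near}, the segments from $x$ to the ends of $\alpha$ pass within $s+2$ of $z'$. By convexity of the distance, they pass within $t(s+2)/(r-s)\leq1$ of $z$. So we have a $t$-shore. Let $\xi\in\Xi'_q$ be within $\varepsilon$ of its direction. The bottom of the sector $x\Sigma(\xi)$ then consists of enclosed points.

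We claim that the chord meets this sector. Suppose not, and split $\alpha$ in two at $(x,q)$. Each part has both ends outside the sector, misses the bottom, and misses one side by Lemma~\ref{lem:barrier}. The axis of the sector can be pushed, inside the sector, onto the bottom and the missed side. So each part has algebraic intersection number zero with this axis. Then $\widehat\alpha$ has winding number zero around the midpoint of the bottom, a contradiction.

\emph{Step 3: linearly many positions.}
Let $u$ be a point of the chord in $x\Sigma(\xi)$. The segment $[x,u]$ stays within $L+\kappa+1$ of the ray $x[o,\xi)$, and it passes within $2$ of $c$ by \eqref{eq:near}. So $x^{-1}c$ lies within $L+\kappa+3$ of one of the finitely many rays $[o,\xi)$ with $\xi\in\bigcup_q\Xi'_q$. Its distance to $o$ lies in $[r,r+s+\kappa]$. These conditions confine $x^{-1}c$ to a union of $O(s)$ discs of radius $1$.

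Since $W$ acts properly and cocompactly, the number of $x\in W$ such that $x^{-1}c$ lies in a given disc of radius $1$ is bounded independently of $c$ and of the disc. So there are at most $C_1s$ positions $x$, where $C_1$ depends on neither $s$ nor $r$. Choosing $s$ with $\exp(s/2)/4>C_1s$ contradicts Step~1.
\end{proof}

\subparagraph*{End of the proof.}
We now consider the whole automaton. The sets $F(1,q)$ and $P(1,q)$ still refer to runs inside the component of $q$.

\begin{proof}[Proof of Theorem~\ref{thm:runs}]
\emph{Runs are quasiconvex.}
Let $\alpha$ be a run inside one component, and let $p$ be a point of its chord at distance $R>0$ from $\alpha$. Take the two points at distance $R/2$ from $p$ on the perpendicular to the chord. They are at distance at least $R/2$ from $\widehat\alpha$, and their winding numbers differ by one. So $R$ is bounded, by Lemma~\ref{lem:depth}. A general run consists of boundedly many \emph{pieces}, each inside one component, joined by single transitions. Hyperbolic polygons with boundedly many sides are uniformly thin. So there is $r_1$ such that any segment between two positions of a run lies within $r_1$ of the run.

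Let $T$ be the trace of a run and $x\in\hull(T)$. The five walls around the pentagon centered at $x$ cut off five open half-planes. They cover $\partial\Hyp$, and none of them contains $T$. By compactness, either $T$ has a point at bounded distance from $x$, or two points of $T$ are seen from $x$ under an angle bounded away from zero. In the second case the segment between them passes at bounded distance from $x$. Hence there is $r_2$ such that $\hull(T)\subseteq T^{+r_2}$ for every trace $T$.

\emph{Limit sets.}
Let $\Lambda_q^+$ and $\Lambda_q^-$ be the sets of accumulation points of $F(1,q)$ and $P(1,q)$ in $\partial\Hyp$. The center $\xi$ of a horoball missed by $F(1,q)$ is not in $\Lambda_q^+$, since otherwise the ray $[o,\xi)$ would lie within $r_1$ of $F(1,q)$. So $\Lambda_q^+\neq\partial\Hyp$ for every $q$.

We claim that the closed set $K_q=\Lambda_q^+\cap\Lambda_q^-$ has empty interior. Suppose that it contains an open interval $I$, and let $\eta\in I$. There are a state $p$ in the component of $q$ and elements $g_n$ tending to $\eta$ such that $(g_n,p)\to(1,q)$. Then $g_n\Lambda_p^+\supseteq\Lambda_q^+\supseteq I$. Seen from $g_n$, the angular size of $I$ tends to $2\pi$. So the closed set $\Lambda_p^+$ is all of $\partial\Hyp$, a contradiction. Consequently the finite union
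\[
Z=\bigcup_q\ \bigcup_{f\in B(1,r_2)}fK_q
\]
is closed and nowhere dense.

\emph{Conclusion.}
Suppose that the theorem fails. After translating, there are runs $\alpha_n$ with traces $T_n$ such that $B(1,n)\subseteq T_n^{+r_2}$. Passing to a subsequence, the $\alpha_n$ have the same number of pieces, and the ends of these pieces converge to the points of a finite set $E\subseteq\Hyp\cup\partial\Hyp$. By (W4) there is a hyperbolic element $h\in W$ with attracting point $h^+\notin Z$ and repelling point outside $E$.

Fix $j\geq1$. For large $n$, the run $\alpha_n$ visits a configuration $(h^{-j}f,q)$ with $f\in B(1,r_2)$. If $a_n$ and $b_n$ are the ends of the piece containing it, then $f^{-1}h^ja_n\in P(1,q)$ and $f^{-1}h^jb_n\in F(1,q)$. Letting $n\to\infty$ along a subsequence, we find $f$, $q$ and $a,b\in E$ such that $f^{-1}h^ja$ is in the closure of $P(1,q)$ and $f^{-1}h^jb$ is in the closure of $F(1,q)$. The same $f,q,a,b$ occur for infinitely many $j$, and both $h^ja$ and $h^jb$ tend to $h^+$. Therefore $f^{-1}h^+\in K_q$, which contradicts $h^+\notin Z$.
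\end{proof}

\subsection{Modules of lamp configurations}

Let $W_0\leq W$ have finite index. Let $\nu_1,\dots,\nu_m\in A^{(W)}$ be supported in $B(1,\rho)$, where $\rho\geq1$, and let $N$ be the group generated by their $W_0$-translates. For a finitely supported map $\lambda:W_0\to(\Z/e)^m$, put
\[
\partial\lambda=\sum_{g\in W_0}\sum_{i=1}^m\lambda_i(g)\,g\nu_i
\qquad\text{and}\qquad|\lambda|=|\supp\lambda|.
\]
Thus $N$ is the image of $\partial$.

\begin{theorem}\label{thm:modules}
From $W_0$ and $\nu_1,\dots,\nu_m$ one can compute $D$ with the following property. For every nonempty finite convex set $X$ and every $f\in N$ supported in $X$, there is $\lambda$ with $\partial\lambda=f$ and $\supp\lambda\subseteq X^{+D}$.
\end{theorem}

We will cut a minimal $\lambda$ along a sequence of nested walls. Along one wall the problem is one-dimensional, so the part that is cut off can be replaced at a cost proportional to the length of the cut. Minimality then forces the cuts to grow exponentially, and near an outermost point of $\supp\lambda$ there is no room for this.

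\subparagraph*{Along one wall.}
The walls that cross a wall $\ell$ are pairwise disjoint. They divide the plane into \emph{slabs} indexed by $\Z$. The \emph{strip} of $\ell$ is the set of $x\in W$ such that $B(x,\rho)$ meets both sides of $\ell$. Let $f\in N$ be supported in this strip, and let $w$ be the least number of consecutive slabs that contain $\supp f$. An integer $C\geq1$ is \emph{good for $(\ell,f)$} if $f=\partial\lambda$ for some $\lambda$ with $|\lambda|\leq Cw$.

\begin{lemma}\label{lem:strip}
Some integer is good for all pairs $(\ell,f)$.
\end{lemma}
\begin{proof}
There are finitely many $W_0$-orbits of walls, so we may fix $\ell$. Some $\tau\in W_0$ is a nontrivial translation along $\ell$. Grouping consecutive slabs, we divide the strip into finite blocks $\tau^j\Phi$ with $j\in\Z$. Consider the nonzero elements of $N$ supported in the strip. Up to translation, the restriction of such an element to its last nonzero block takes finitely many values. Choose one element for each value, and let $b$ bound the number of blocks that they span.

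If $f$ spans more than $b$ blocks, subtracting a translate of a chosen element reduces its span. Up to translation, only finitely many elements span at most $b$ blocks. So $f$ is a sum of at most $w$ translates of elements of a fixed finite subset of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modules}]
For an integer $C\geq1$, put $C'=2\rho C(2\rho+2)$, and let $J\geq1$ be the least integer with $(1+1/C')^{J-1}>J(8J+14)$. Consider the pairs $(\ell,\partial\mu)$ such that $\ell$ separates two points of $B(1,2J+2)$, the map $\mu$ is supported in $B(1,4J+7)$, and $\partial\mu$ is supported in the strip of $\ell$. They form a finite computable list. That $C$ is good for a given pair can be confirmed by exhaustive search. By Lemma~\ref{lem:strip}, running these searches in parallel for all $C$ eventually yields a $C$ that is good for its whole list. We show that $D=2J+2$ works.

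Let $\lambda$ satisfy $\partial\lambda=f$ with $|\lambda|$ minimal. Let $p\in\supp\lambda$ be farthest from $X$, and suppose that $d(p,X)>D$. Translating by an element of $W_0$, we may assume $p=1$. Consider the first $2J+2$ walls crossed by a shortest path from $p$ to $X$. Their half-spaces containing $p$ miss $X$. Two of these half-spaces are nested unless their walls cross, and no three walls cross pairwise. By Dilworth's theorem they include a chain $U_1\subsetneq\dots\subsetneq U_{J+1}$, with walls $\ell_1,\dots,\ell_{J+1}$.

\emph{The part of $\supp\lambda$ in $U_J$ is bounded.}
Let $x\in\supp\lambda\cap U_J$. Let $\mathcal W(x)$ and $\mathcal W(p)$ be the sets of walls separating $x$ and $p$ from $X$, so that $|\mathcal W(x)|\leq|\mathcal W(p)|$. A wall separating $x$ from $p$ that meets $\ell_{J+1}$ also crosses $\ell_J$, so there is at most one such wall. Any other wall separating $x$ from $p$ lies entirely on the side of $\ell_{J+1}$ that contains $p$. It therefore belongs to exactly one of $\mathcal W(x)$ and $\mathcal W(p)$, and in the second case it is among the first $2J+2$ walls. Hence
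\[
|\mathcal W(x)\setminus\mathcal W(p)|\leq|\mathcal W(p)\setminus\mathcal W(x)|\leq2J+3,
\qquad\text{and so}\qquad d(x,p)\leq4J+7.
\]

\emph{Cutting.}
Call two elements linked if they are at distance at most $2\rho$. For $j\leq J$, let $Z_j$ be the component of $p$ in $\supp\lambda\cap U_j$ for this relation. Then $Z_1\subseteq\dots\subseteq Z_J$. Put $f_j=\partial(\lambda|_{Z_j})$. By minimality, $f_j\neq0$.

Let $x\in\supp f_j$. The ball $B(x,\rho)$ meets $Z_j$. If it were contained in $U_j$, all its points in $\supp\lambda$ would be in $Z_j$, and we would have $f_j(x)=f(x)=0$. So $f_j$ is supported in the strip of $\ell_j$, and $(\ell_j,f_j)$ is on the list.

Let $w_j$ be the number of walls that cross $\ell_j$ and separate two points of $Z_j$. Then $\supp f_j$ lies in $w_j+2\rho+1$ consecutive slabs. We may replace $\lambda|_{Z_j}$ by any other preimage of $f_j$, so minimality gives
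\begin{equation}\label{eq:upper}
|Z_j|\leq C(w_j+2\rho+1).
\end{equation}

\emph{Counting walls.}
A spanning tree of linked pairs shows that at most $2\rho(|Z_j|-1)$ walls separate two points of $Z_j$. Among these are, for each $i\leq j$, the $w_i$ walls that cross $\ell_i$ and separate two points of $Z_i$. At most one of them crosses an earlier wall of the chain, because such a wall crosses $\ell_{i-1}$. Moreover, since $f_j\neq0$, the set $Z_j$ has a point within $2\rho$ of $W\setminus U_j$. So the walls $\ell_i$ with $i\leq j-2\rho$ also separate two points of $Z_j$.

Put $u_i=\max(w_i,1)$ and $\sigma_j=u_1+\dots+u_j$. We have found at least $\sigma_j-2\rho$ distinct walls. Together with \eqref{eq:upper}, this gives
\[
\sigma_j\leq2\rho|Z_j|\leq C'u_j.
\]
Thus $\sigma_j\geq(1+1/C')\sigma_{j-1}$, and $\sigma_J\geq(1+1/C')^{J-1}$. But every $Z_j$ has diameter at most $8J+14$, so $\sigma_J\leq J(8J+14)$. This contradicts the choice of $J$.
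\end{proof}

\section{Decidability for finite abelian lamps}

\begin{theorem}\label{thm:decidable}
If $G$ is a virtual surface group and $A$ is a finite abelian group, then rational subset membership is decidable in $A\wr G$.
\end{theorem}

The proof of Theorem~\ref{thm:runs} gives no value for $k$, but MSO logic lets us find one. We then replace each wide component by a module and an automaton that follows shortest paths.

\begin{lemma}\label{lem:test}
Given an automaton and $k$, one can decide whether all its runs have $k$-narrow traces. One can also decide whether a given component is wide.
\end{lemma}
\begin{proof}
If some run has a trace that is not $k$-narrow, consider a shortest such run. By Lemma~\ref{lem:thicken} its trace is $(k+1)$-narrow. So it suffices to decide whether some finite convex $(k+1)$-narrow set $Y$ admits a set $Z$ of configurations with positions in $Y$ such that:
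\begin{itemize}
\item any two elements of $Z$ are joined, in at least one direction, by a run inside $Y$;
\item some ball $B(y,k)\subseteq Y$ lies in every convex subset of $Y$ that contains the positions of $Z$.
\end{itemize}
A set of configurations is a tuple of vertex sets, and reachability and convexity are expressible in MSO. So Lemma~\ref{lem:mso} applies.

A wide component has runs that visit any finite subset of a subgroup of finite index, and the convex hull of such a subgroup is $W$. By Theorem~\ref{thm:runs}, a component is therefore not wide if and only if its runs are $k$-narrow for some $k$. This is semi-decidable.

Conversely, fix a state $q$ of the component. For each state $p$ of the component, fix paths from $q$ to $p$ and from $p$ to $q$, with labels $u_p$ and $v_p$ (trivial if $p=q$). Let $\mathcal X$ consist of the elements $u_pv_p$, together with the elements $u_p\,x\,v_{p'}$ for the transitions of the component from $p$ to $p'$ with label $x$. These are labels of closed paths at $q$, and the group they generate contains all such labels. So $M_q$ is a subgroup of finite index if and only if $\pi(\mathcal X)$ generates a subgroup of finite index and $\pi(\mathcal X)^{-1}\subseteq M_q$. The first condition is semi-decidable by coset enumeration, and the second by search.
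\end{proof}

\begin{lemma}\label{lem:normal}
Every rational subset of $A\wr W$ is effectively a finite union of sets $N\cdot R$. Here $N\leq A^{(W)}$ is generated by the $W_0$-translates of finitely many elements, $W_0$ is a normal subgroup of finite index of $W$, and $R$ is accepted by an automaton without wide component.
\end{lemma}
\begin{proof}
A path enters each component at most once. So the given set is a finite union of products in which each factor is either the label of one transition, or the set of labels of the paths from $p$ to $p'$ inside one component.

Consider a wide component, with a state $q$ such that $M=M_q$ is a subgroup of finite index. Let $K$ be the monoid of labels of closed paths at $q$. For $x\in K$ there is $y\in K$ with $xy\in A^{(W)}$, hence $(xy)^e=1$. So $K$ is a group. With the notation of the previous proof, $K$ is generated by $\mathcal X$, and the labels of the paths from $p$ to $p'$ form the set $u_p^{-1}Kv_{p'}^{-1}=v_pKu_{p'}$.

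Compute a finite presentation of $M$ on the generators $\pi(\mathcal X)$, and evaluate its relators in $K$. The resulting elements normally generate $N_K=K\cap A^{(W)}$ in $K$. In other words, their $M$-translates generate $N_K$.

Next choose representatives of the right cosets of $M$, including $1$. For each representative $t$ and each $s\in S$, write $ts=mt'$ with $m\in M$ and $t'$ a representative, and choose $\widetilde m\in K$ with $\pi(\widetilde m)=m$. Create a transition from $t$ to $t'$ with label $t^{-1}\widetilde mt'$, whose projection is $s$. Keep only the paths from $1$ to $1$ that spell reduced words, by taking the product with an automaton for these words. The accepted set $R_K$ satisfies $R_K\subseteq K$ and $\pi(R_K)=M$, so $K=N_KR_K$. Closed paths of this automaton spell reduced words. Hence its monoids $M_{q'}$ have no nontrivial invertible element, and it has no wide component.

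Let $W_0$ be a normal subgroup of finite index contained in all the groups $M$ obtained in this way. In each product, move the factors $N_K$ to the left using $yN_K=(\pi(y)N_K)\,y$. The translate $\pi(y)N_K$ depends only on the coset $\pi(y)W_0$, and it is generated by the $W_0$-translates of a computable finite set. Take the union over all choices of one such coset for each wide factor. For each choice, let $N$ be the sum of the corresponding translates. Let $R$ be accepted by the concatenation of the remaining automata, with the states enriched by the current coset in $W/W_0$ so as to enforce the choice. This enrichment can only shrink the monoids $M_{q'}$. By Lemma~\ref{lem:monoid}, it creates no wide component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decidable}]
By (R1) and (R2), it suffices to treat $A\wr W$ for all finite abelian groups $A$. It also suffices to test membership of the identity. By Lemma~\ref{lem:normal}, we must then decide whether an automaton without wide component has an accepting run from position $1$ to position $1$ whose lamp configuration lies in $N$. Call such a run a solution.

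Choose $\rho\geq1$ such that $B(1,\rho)$ supports the generators of $N$ and the lamp parts of all labels. By Theorem~\ref{thm:runs} and Lemma~\ref{lem:test}, we can compute $k$ such that all traces are $k$-narrow. Compute $D$ by Theorem~\ref{thm:modules}. Suppose that a solution exists, with trace $T$ and lamp configuration $f$, and put $X=\hull(T^{+\rho})$. Then $f=\partial\lambda$ with $\supp\lambda\subseteq X^{+D}$. The set $Y=\hull(X^{+(D+\rho)})$ is finite and convex, and it is $(k+D+2\rho)$-narrow by Lemma~\ref{lem:thicken}. It contains the balls of radius $\rho$ around all points of $T\cup\supp\lambda$. By Lemma~\ref{lem:mso}, it remains to express in MSO that a convex set $Y$ contains a run and a map $\lambda$ of this kind.

The formula chooses a vertex to play the role of $1$, and the coloring of $Y$ by $W/W_0$ that this choice determines. It chooses $\lambda$, which is a tuple of vertex sets. Let $\Gamma$ be the directed graph of the configurations $(y,q)$ with $B(y,\rho)\subseteq Y$, with one arc for each step. Arcs are indexed by a vertex and a transition, so we can quantify over maps from arcs to $\Z/e$.

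The lamp configuration of a run depends only on the number of times, modulo $e$, that it uses each arc. A vector of residues arises from a run from $u$ to $v$ in $\Gamma$ if and only if it is the sum of
\begin{itemize}
\item the indicator of a simple path from $u$ to $v$, and
\item a circulation modulo $e$, all of whose arcs lie inside strongly connected components of $\Gamma$ that meet this path.
\end{itemize}
Indeed, any run is a simple path with closed walks inserted at its vertices. Conversely, on a strongly connected graph a circulation modulo $e$ lifts to an integer circulation. Adding a large multiple of $e$ times a positive circulation makes it positive, and by Euler's theorem it then comes from a closed walk.

This description is expressible in MSO. Finally, the equation $f=\partial\lambda$ at a given vertex involves only the values chosen within distance $\rho$ of that vertex.
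\end{proof}

The next statement collects some special cases. The second item comes from Example~\ref{ex:linear}. The third also uses \cite{LSZ} and the fact that a finitely generated discrete group of isometries of $\Hyp$ is virtually free or a virtual surface group.

\begin{corollary}
Let $G$ be a virtual surface group and $A$ a finite abelian group. The following problems are decidable:
\begin{itemize}
\item subgroup and submonoid membership in $A\wr G$, and rational subset membership in $G$;
\item membership in finitely generated submodules of $(\Z/n)[G]^m$, for $n\geq2$;
\item rational subset membership in $A\wr G'$, for any finitely generated discrete group $G'$ of isometries of $\Hyp$.
\end{itemize}
\end{corollary}

\section{Other lamp groups}\label{sec:undec}

With non-commuting lamps, several reversible passes over the same region can compute commutators, and commutators test nonlinear conditions.

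\begin{theorem}\label{thm:undecidable}
If $G$ is a virtual surface group and $H$ is a finitely generated group that is infinite or non-abelian, then rational subset membership is undecidable in $H\wr G$.
\end{theorem}

If $H$ has an element of infinite order, then $H\wr G$ contains $\Z\wr\Z$, where the problem is undecidable \cite{LSZ}. So we may assume that $H$ is a torsion group. It is then non-abelian, since a finitely generated abelian torsion group is finite.

Choose non-commuting $a,b\in H$ with $\ord(a)+\ord(b)$ minimal. For each prime $p$ dividing $\ord(a)$, the element $a^p$ commutes with $b$. So $\ord(a)$ is a power of a single prime $p$. Likewise $\ord(b)$ is a power of a prime $q$, and $b^q$ commutes with $a$. For integers $y$ and $z$ we obtain
\begin{equation}\label{eq:comm}
[a^y,b^z]=1\iff p\mid y\ \text{ or }\ q\mid z.
\end{equation}
Let $G_0\leq G$ have finite index at least $3$ and be isomorphic to an orientation-preserving subgroup of finite index of $W$. By (R2), $H^3\wr G_0$ embeds in $H\wr G$, so it suffices to treat this group.

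\subparagraph*{Disjointness systems.}
A \emph{linear form} in $y=(y_1,\dots,y_m)\in(\Z^{(G_0)})^m$ is a map $L$ given by a finite sum $(Ly)(v)=\sum_{i,g}c_{i,g}\,y_i(vg)$ with integer coefficients. A \emph{disjointness system} has two such unknown tuples $y$ and $z$. It consists of finitely many conditions of the following kinds, where $L$, $L'$, $Y$, $Z$ are linear forms and $f,f'\in\Z^{(G_0)}$:
\begin{itemize}
\item congruences $Ly\equiv f\pmod p$ and $L'z\equiv f'\pmod q$;
\item \emph{disjoint pairs} $(Y,Z)$, which require that $p\mid(Yy)(v)$ or $q\mid(Zz)(v)$ for every $v\in G_0$.
\end{itemize}

\begin{lemma}\label{lem:systems}
Solvability of disjointness systems is undecidable.
\end{lemma}
\begin{proof}
By the Novikov--Boone theorem, it is undecidable whether a given generator $x_0$ is trivial in a given finite presentation with relators of length at most $3$.

A \emph{pattern} at $v\in W$ labels each of the five edges leaving $v$ by a generator, the inverse of a generator, or a blank. Read counterclockwise, its non-blank labels must spell either $xx^{-1}$ or a cyclic permutation of a relator or of its inverse. There is one more pattern, the \emph{seed} $\sigma_0$, whose only non-blank label is $x_0$ on the edge $s_0$. A \emph{picture} assigns patterns to a finite set of vertices, with the seed at $1$ and nowhere else. Whenever $v$ gives a non-blank label $x$ to its edge $s$, the vertex $vs$ must belong to the set and give the label $x^{-1}$ to the same edge.

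A picture exists if and only if $x_0$ is trivial. Indeed, the component of the seed in a picture is dual to a van Kampen diagram for $x_0$. Conversely, the dual of such a diagram is a plane graph of maximum degree at most $3$. After subdivision it is a plane subgraph of a $3$-connected cubic plane graph, obtained from a large piece of the hexagonal grid. The Cayley graph of $W$ has unbounded treewidth \cite{KL}, so it contains a subdivision of this cubic graph \cite{RS5}. By Whitney's theorem the cyclic orders at the vertices are the right ones, up to a global reflection. The symmetries of the plane Cayley graph act transitively on flags, so we can correct the orientation and move the seed to its place.

We now use unknowns $y_\sigma(v)$ and $z_\sigma(v)$, for $v\in W$ and $\sigma$ a pattern at $v$, and one more unknown $z_*(v)$. Put $\bar z=\sum_\sigma z_\sigma$, and let $\delta_1$ be the indicator of $1$. The congruences are $y_{\sigma_0}\equiv\delta_1\pmod p$, $z_*\equiv\delta_1\pmod q$, and
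\[
\sum_{\sigma(s)=x}y_\sigma(v)\equiv\sum_{\sigma(s)=x^{-1}}y_\sigma(vs)\pmod p
\]
for all $v$, all $s\in S$ and all non-blank labels $x$. The disjoint pairs are
\[
\bigl(y_{\sigma_0}(v),\ \bar z(v)-z_*(v)\bigr),\qquad
\bigl(y_\sigma(v),\ \bar z(v)-\bar z(vs)\bigr),\qquad
\bigl(y_\sigma(v),\ z_\tau(v)\bigr)\ \text{ for }\sigma\neq\tau.
\]
A function on $W$ is a finite tuple of functions on $G_0$, and $G_0$ preserves orientation. So this is a disjointness system.

Given a picture, let $y_\sigma$ and $z_\sigma$ be the indicator of the pattern $\sigma$, and let $z_*=\delta_1$. In addition, set $z_{\sigma_0}=1$ on the neighbors of the picture that lie outside it. This is a solution.

Conversely, given a solution, let $\Omega$ be the connected component of $1$ in the set of vertices where some $y_\sigma$ is nonzero modulo $p$. The first two families of pairs give $\bar z\equiv1\pmod q$ on $\Omega$. So at each $v\in\Omega$ some $z_\tau(v)$ is nonzero modulo $q$. By the third family, exactly one $y_\sigma(v)$ is nonzero modulo $p$. The congruences show that these patterns form a picture on $\Omega$.
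\end{proof}

\subparagraph*{Merging many conditions into one.}
We have only three lamps per vertex, whereas a system has arbitrarily many conditions. Fix a computable sequence $g_1,g_2,\dots$ that freely generates a free subgroup of $G_0$. For finitely supported maps $c_1,\dots,c_k$ from $G_0$ to any group, put
\[
\mu(c_1,\dots,c_k)(v)=\prod_{i=1}^kc_i(v)\,c_i(vg_i)^{-1}.
\]
The following is a variant of the classical fact that the augmentation ideal of a free group is a free module.

\begin{lemma}\label{lem:merge}
If $\mu(c_1,\dots,c_k)$ is trivial, then all the $c_i$ are trivial.
\end{lemma}
\begin{proof}
Attach the value $c_i(v)$ to the edge $\{v,vg_i^{-1}\}$. The edges with a nontrivial value form a finite forest. If this forest has an edge, then at one of its leaves the product has exactly one nontrivial factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Consider a disjointness system with pairs $(Y_i,Z_i)$ for $1\leq i\leq k$, and put $c_i(v)=[a^{(Y_iy)(v)},b^{(Z_iz)(v)}]$. Expanding $\mu(c_1,\dots,c_k)$ gives a pointwise product
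\[
\prod_{j=1}^Ja^{A_jy}\,b^{B_jz}
\]
for some linear forms $A_j$ and $B_j$, possibly zero. By \eqref{eq:comm} and Lemma~\ref{lem:merge}, this product is trivial if and only if the conditions of all the disjoint pairs hold.

Introduce copies $y^1,\dots,y^J$ of $y$. Require that they agree modulo $\ord(a)$, and that $y^1$ satisfies the congruences modulo $p$. After multiplying the latter by $\ord(a)/p$, this is a finite system of congruences modulo $\ord(a)$. On maps with values in $\Z/\ord(a)$, the map $\mu$ is an injective homomorphism. So this system is equivalent to a single congruence $\sum_jL_jy^j\equiv f$ modulo $\ord(a)$. In the same way, copies $z^1,\dots,z^J$ of $z$ give a single congruence $\sum_jL'_jz^j\equiv f'$ modulo $\ord(b)$.

Define subgroups of $(H^3)^{(G_0)}$ by
\[
N_j=\bigl\{(a^{L_jy},\,1,\,a^{A_jy})\bigr\},\qquad
N'_j=\bigl\{(1,\,b^{L'_jz},\,b^{B_jz})\bigr\},
\]
where $y$ and $z$ range over all tuples. Each is generated by the $G_0$-translates of a computable finite set. So $N_jG_0$ and $N'_jG_0$ are finitely generated subgroups of $H^3\wr G_0$, and their product
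\[
(N_1G_0)(N'_1G_0)\cdots(N_JG_0)(N'_JG_0)=N_1N'_1\cdots N_JN'_J\,G_0
\]
is a rational subset. It contains the lamp configuration $(a^f,b^{f'},1)$ if and only if the system has a solution: the first two coordinates enforce the congruences and the agreement of the copies, and the third enforces the disjoint pairs. Lemma~\ref{lem:systems} concludes the proof.
\end{proof}

\section{Perspectives}

Our algorithm comes with no complexity bound. The constant $k$ of Theorem~\ref{thm:runs} is obtained by compactness and the constant $C$ in the proof of Theorem~\ref{thm:modules} by a finiteness argument, and both are then found by search. Explicit bounds would be of interest even for $H=1$.

For non-abelian torsion lamps, the undecidable instances of Section~\ref{sec:undec} are products of many subgroups. We do not know whether subgroup or submonoid membership is decidable in $H\wr G$ when $H$ is finite and non-abelian.

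Finally, one may ask for a corrected form of the conjecture of \cite{LSZ}. Which finitely presented groups $G$ give a decidable problem in $(\Z/2)\wr G$? The class contains the virtually free groups and the virtual surface groups, and it contains no group with a subgroup $\Z^2$. Free products of surface groups and free groups are the next cases to examine.

\begin{thebibliography}{99}

\bibitem{ABDFR} L.~Asencio-Mart\'in, J.~R. Britnell, A.~Duncan, D.~Francoeur and S.~Rees. Stallings foldings for rational subsets of automatic groups. arXiv:2607.26284, 2026.

\bibitem{ABM} N.~Aubrun, S.~Barbieri and E.~Moutot. The domino problem is undecidable on surface groups. In \emph{MFCS 2019}. arXiv:1811.08420.

\bibitem{Avramidi} G.~Avramidi. Division in group rings of surface groups. arXiv:2101.00682, 2021.

\bibitem{BC} H.-J. Bandelt and V.~Chepoi. Metric graph theory and geometry: a survey. \emph{Contemp. Math.} 453:49--86, 2008.

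\bibitem{BS} L.~Bartholdi and V.~Salo. Snakes can be fooled into thinking they live in a tree. arXiv:2409.14525, 2024.

\bibitem{Beardon} A.~F. Beardon. \emph{The Geometry of Discrete Groups}. Springer, 1983.

\bibitem{Benois} M.~Benois. Parties rationnelles du groupe libre. \emph{C. R. Acad. Sci. Paris} 269:1188--1190, 1969.

\bibitem{Courcelle} B.~Courcelle. The monadic second-order logic of graphs I. Recognizable sets of finite graphs. \emph{Inform. and Comput.} 85:12--75, 1990.

\bibitem{CE} B.~Courcelle and J.~Engelfriet. \emph{Graph Structure and Monadic Second-Order Logic}. Cambridge University Press, 2012.

\bibitem{Davis} M.~W. Davis. \emph{The Geometry and Topology of Coxeter Groups}. Princeton University Press, 2008.

\bibitem{Dong} R.~Dong. Standard bases for shift-stable groups and Subgroup Membership in wreath products. arXiv:2608.24620, 2026.

\bibitem{FG} I.~Foniqi and R.~D. Gray. Magnus submonoids and membership problems in one-relator, surface and hyperbolic groups. arXiv:2509.24480, 2025.

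\bibitem{Grunschlag} Z.~Grunschlag. \emph{Algorithms in Geometric Group Theory}. PhD thesis, University of California, Berkeley, 1999.

\bibitem{JS} M.~Jacques and I.~Short. Semigroups of isometries of the hyperbolic plane. arXiv:1609.00576, 2016.

\bibitem{KSS} M.~Kambites, P.~V. Silva and B.~Steinberg. On the rational subset problem for groups. \emph{J. Algebra} 309:622--639, 2007.

\bibitem{KL} D.~Kuske and M.~Lohrey. Logical aspects of Cayley-graphs: the group case. \emph{Ann. Pure Appl. Logic} 131:263--286, 2005.

\bibitem{Lohrey} M.~Lohrey. The rational subset membership problem for groups: a survey. In \emph{Groups St Andrews 2013}. Cambridge University Press, 2015.

\bibitem{LS} M.~Lohrey and B.~Steinberg. Tilings and submonoids of metabelian groups. \emph{Theory Comput. Syst.} 48:411--427, 2011.

\bibitem{LSZ} M.~Lohrey, B.~Steinberg and G.~Zetzsche. Rational subsets and submonoids of wreath products. \emph{Inform. and Comput.} 243:191--204, 2015. arXiv:1302.2455.

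\bibitem{RS3} N.~Robertson and P.~D. Seymour. Graph minors III. Planar tree-width. \emph{J. Combin. Theory Ser. B} 36:49--64, 1984.

\bibitem{RS5} N.~Robertson and P.~D. Seymour. Graph minors V. Excluding a planar graph. \emph{J. Combin. Theory Ser. B} 41:92--114, 1986.

\bibitem{Schupp} P.~E. Schupp. Coxeter groups, 2-completion, perimeter reduction and subgroup separability. \emph{Geom. Dedicata} 96:179--198, 2003.

\bibitem{Scott} P.~Scott. Subgroups of surface groups are almost geometric. \emph{J. London Math. Soc.} 17:555--565, 1978.

\end{thebibliography}

\end{document}
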